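\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CH}{\operatorname{CH}}

\begin{document}

\title{The stable Chow ring of the moduli of curves with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group. We compute the stable rational Chow ring of the moduli spaces of smooth curves with an \'etale $G$-cover, defined as an inverse limit over the genus. On each stable component it is the polynomial ring on the $\kappa$-classes. We deduce the same result for Prym curves and for even and odd spin curves.
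\end{abstract}

\maketitle

\section*{Introduction}

Mumford defined the Chow ring of $\cM_g$ and its classes $\kappa_i$ in \cite{Mum}, and conjectured that these classes freely generate the stable rational cohomology. The stability theorem is due to Harer \cite{Har1}, the independence of the $\kappa_i$ to Miller and Morita (\cite{Mil}, \cite{Mor}), and the conjecture was proved by Madsen and Weiss \cite{MadWei}. The topological theory extends to curves with a level structure. See \cite{Har2} and \cite{Gal} for spin structures, and \cite{GMTW} and \cite{Put} for covers with a finite Galois group.

Much less is known about Chow rings. The rational Chow ring of $\cM_g$ is generated by the $\kappa_i$ for $g\leq 9$ (see \cite{CanLar}), but not for $g=12$ \cite{vZe}; we refer to \cite{Lar} for a survey. For covers of $\cM_g$ the available computations are also confined to small genus, as in the case of Prym curves of genus $6$ \cite{R6}. These computations rely on explicit parametrizations, which do not exist in large genus.

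In this paper we prove the Chow-theoretic form of Mumford's conjecture for curves with an \'etale $G$-cover, where $G$ is any finite group. Attaching a fixed cover to a varying one gives homomorphisms between Chow rings which lower the genus. We show that, when the fixed cover is large enough, every class of a given codimension is sent to a tautological class. Consequently the inverse limit of the Chow rings is $\QQ[\kappa_1,\kappa_2,\dots]$ on each stable component. The same follows for Prym curves and for spin curves.

The method is to enlarge a given family to a family of singular curves which moves in a linear system, and then to control what is lost by removing a discriminant. Linear systems on rational surfaces were used in a related way by Pandharipande and Schmitt \cite{PanSch} to produce tautological zero-cycles. We treat discriminants by pushing forward from linear incidence loci, as is done for plane quartics in \cite{DiLorFulVis} and \cite{Per}. A level structure, however, does not follow a plane curve when the curve moves. We overcome this with spectral curves \cite{BNR}, which trivialize a power of the family, and with the nilpotence theorem of Voevodsky and Voisin (\cite{Voe}, \cite{Voi}), which allows us to extract a root.

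\subsection*{Outline of the paper}

Section~\ref{sec:1} introduces the moduli spaces, the stabilization homomorphisms and an equivalence relation on families of covers. It ends with the strategy of the proof.

In Section~\ref{sec:2} we study plane models of curves without level structure. In Section~\ref{sec:3} we use spectral curves to pass to arbitrary $G$-covers. Both constructions work away from a discriminant, and Section~\ref{sec:4} describes the classes supported there.

Section~\ref{sec:5} puts these results together by induction on the codimension. The statement in finite genus is Theorem~\ref{theo:main}, the stable Chow ring is computed in Theorem~\ref{theo:stable}, and Prym and spin curves are treated in Corollary~\ref{cor:spin}.

\section{Preliminaries and strategy}\label{sec:1}

We work over $\mathbb{C}$ and fix a finite group $G$. Chow groups have rational coefficients; we use the intersection theory of \cite{Ful} and \cite{Vis}. The letters $S$ and $Y$ denote smooth quasi-projective schemes. An \emph{affine bundle} is a torsor under a vector bundle.

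\subsection*{Moduli stack of $G$-covers}

Let $\Mbar^G_{g,n}$ be the stack of admissible $G$-covers $P\to C$ of stable curves $(C,p_1,\dots,p_n)$ of genus $g$, unramified over the markings, together with a point $\tilde p_i\in P$ over each $p_i$. The curve $P$ may be disconnected. We use the following facts from \cite{ACV} and \cite{JKK}. The stack $\Mbar^G_{g,n}$ is a smooth proper Deligne--Mumford stack, and its boundary is a normal crossings divisor. There are gluing and forgetful morphisms. The locus where $P\to C$ is a $G$-torsor is open, and it is \'etale over $\Mbar_{g,n}$. We often denote a cover by its base curve.

For $g\geq2$ and $n\geq1$, let $\cF_{g,n}$ be the moduli space of these objects with $C$ smooth, together with a nonzero tangent vector at $p_1$. It is a smooth quasi-projective scheme, and it is the algebraic counterpart of the moduli of surfaces with one boundary circle. The ring $\CH^*(\cF_{g,n}\times Y)$ is the quotient of $\CH^*(\Mbar^G_{g,n}\times Y)$ by the multiples of $\psi_1$ and the classes supported over the boundary.

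\begin{definition}
We denote by $R_{g,n}(Y)\subset\CH^*(\cF_{g,n}\times Y)$ the subring generated by the classes $\kappa_i$ and $\psi_i$, the fundamental classes of the connected components, and the classes pulled back from $Y$. Its elements are called \emph{tautological}.
\end{definition}

\subsection*{Tails and stabilization}

Given $C\in\Mbar^G_{g,n}$ and $D\in\Mbar^G_{h,1}$, glue their first markings to two of the markings of a three-pointed line carrying the trivial torsor. Take the third marking of the line as the new first marking. This defines
$$C\vee D\in\Mbar^G_{g+h,n}.$$
A \emph{tail} is a point $T\in\Mbar^G_{h,1}(\mathbb{C})$, with $h\geq1$, whose cover is a torsor. We write $s_T(C)=C\vee T$.

\begin{lemma}\label{lem:sigma}
Pullback along $s_T$ induces a ring homomorphism
$$\sigma_T\colon\CH^*(\cF_{g+h,n}\times Y)\longrightarrow\CH^*(\cF_{g,n}\times Y).$$
It is $\CH^*(Y)$-linear, commutes with proper pushforward in $Y$, and preserves the classes $\kappa_i$ and $\psi_i$. In particular, it preserves tautological classes.
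\end{lemma}

\begin{proof}
Consider $s_T\colon\cF_{g,n}\to\Mbar^G_{g+h,n}$. Clearly $s_T^*\psi_1=0$. Let $\nu$ be the normalization of the boundary. The fiber product of $\nu$ and $s_T$ consists of one copy of $\cF_{g,n}$ for each node of $C\vee T$. The excess bundle on such a copy is the tensor product of the two tangent lines at the node, and both lines are trivial. Hence $(s_T\times\mathrm{id}_Y)^*(\nu\times\mathrm{id}_Y)_*=0$, and $\sigma_T$ is well defined. The statement about $\kappa_i$ follows from the additivity of $\kappa$-classes under gluing, and the rest is clear.
\end{proof}

\subsection*{Equivalence of families}

Let $M$ be one of our smooth proper stacks. Two morphisms $f,f'\colon S\to M$ are \emph{equivalent} if their graphs have the same class $[f]=[f']$ in $\CH^*(S\times M)$. In this case $f\times\mathrm{id}_Y$ and $f'\times\mathrm{id}_Y$ induce the same pullback for every $Y$. Equivalence is preserved by composition on either side. It can be checked after a finite \'etale surjective base change.

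\begin{lemma}\label{lem:equiv}
The following hold.
\begin{enumerate}
\item Let $B\to S$ be a composite of affine bundles, $\Omega\subset B$ an open subscheme and $F\colon\Omega\to M$ a morphism. If $s_0,s_1\colon S\to\Omega$ are sections, then $F\circ s_0$ and $F\circ s_1$ are equivalent.
\item If $\Omega$ is open in a vector bundle over an open subset of an affine space, then every morphism $\Omega\to M$ is equivalent to a constant one.
\item Any two points of $\Mbar_{h,r}$ whose curves have only rational components are equivalent.
\item If $f,f'\colon S\to M$ map to the same connected component, then the exterior power $([f]-[f'])^{\times N}\in\CH^*(S\times M^N)$ vanishes for $N\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homotopy invariance and localization, the class of the graph is pulled back from $S\times M$ in case (1), and from $M$ in case (2). Both statements follow.

For (3), which is well known, each point lies in the image of a product of spaces $\Mbar_{0,n}$, so it is equivalent to a curve with trivalent dual graph. Any two such graphs are connected by moves which take place in images of $\Mbar_{0,4}$; see \cite{GraVak}.

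For (4), put $\epsilon=[f]-[f']$. Over a geometric point of $S$, the cycle $\epsilon$ is the image of a difference of two points of a smooth projective connected curve. By the theorem of Voevodsky and Voisin (\cite{Voe}, \cite{Voi}), some exterior power of such a difference is rationally trivial. By spreading out and noetherian induction, we can stratify $S$ by smooth subschemes $S_1,\dots,S_r$, with $S_{\geq i}$ closed, such that $\epsilon^{\times N_i}$ vanishes over $S_i$. For $N=\sum N_i$ we have $\epsilon^{\times N}=\epsilon_1\cdots\epsilon_r$, where $\epsilon_i$ vanishes on $S_i\times M^N$. Capping with $\epsilon_i$ sends cycles supported over $S_{\geq i}$ to cycles supported over $S_{\geq i+1}$. The product is therefore zero.
\end{proof}

Set
$$A_n(S)=\bigoplus_{g\geq1}\CH^{3g-3+n}(S\times\Mbar^G_{g,n}).$$
The operation $\vee$ makes $A_1(S)$ a commutative ring without unit, graded by the genus, and it makes $A_n(S)$ a module over this ring. Associativity holds because all points of $\Mbar_{0,4}$ are equivalent. Forgetting $p_2,\dots,p_n$ gives an $A_1(S)$-linear map $A_n(S)\to A_1(S)$. We also obtain
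\begin{equation}\label{eq:comp}
\sigma_{T\vee T'}=\sigma_T\circ\sigma_{T'}=\sigma_{T'}\circ\sigma_T .
\end{equation}
By Lemma~\ref{lem:equiv}(4), the difference of two one-pointed families lying in the same component is nilpotent in $A_1(S)$.

\subsection*{Removing a discriminant}

\begin{definition}\label{def:disc}
Let $V\to S$ be an affine bundle, $\pi\colon W\to S$ a smooth proper morphism, and $Q$ a vector bundle on $W$ of rank $\dim(W/S)+1$. Suppose that a fiberwise affine map $V\times_SW\to Q$ is surjective over an open subset $W^\circ\subset W$ and has no zeros over $W\smallsetminus W^\circ$. We call the image in $V$ of its zero locus a \emph{discriminant of type $(W,Q)$}.
\end{definition}

\begin{lemma}\label{lem:excision}
A discriminant $\Delta$ of type $(W,Q)$ is closed and contains no fiber of $V\to S$. Every class in $\CH^k(V\times Y)=\CH^k(S\times Y)$ supported on $\Delta\times Y$ has the form
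$$\pi_*\bigl(c_{\rm top}(Q)\,\beta\bigr),\qquad\beta\in\CH^{k-1}(W\times Y).$$
\end{lemma}

\begin{proof}
The zero locus $Z$ is an affine bundle over $W^\circ$, and $\dim(Z/S)=\dim(V/S)-1$. The morphism $Z\to\Delta$ is proper and surjective. Hence the class comes from $\CH^{k-1}(Z\times Y)$, which is a quotient of $\CH^{k-1}(W\times Y)$. Finally, the class of $Z$ in $V\times_SW$ is $c_{\rm top}(Q)$.
\end{proof}

\subsection*{Strategy of the proof}

We add auxiliary rational functions to the universal curve and remove finitely many discriminants. Over the resulting scheme $U$, the universal cover becomes equivalent to a constant one once a suitable tail $T$ is attached. Thus $\sigma_T$ sends a class of codimension $k$ to a constant class plus classes supported on the discriminants. By Lemma~\ref{lem:excision}, the latter are built from classes of codimension less than $k$ on powers of the universal curve. The key point is that at most three factors occur, whatever the genus. An induction on $k$ then shows that a second tail makes these classes tautological.

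\section{Plane models of pointed curves}\label{sec:2}

In this section there is no level structure. Let $S$ be connected and let $D\to S$ be a family of smooth connected curves of genus $g'\geq2$. Let $q$ be a section with a nonzero tangent vector, and let $\Sigma\subset D\smallsetminus q$ be finite and \'etale of degree $r$ over $S$. We denote by $\zeta$ a local parameter along $q$, normalized by the tangent vector. Powers of $D$ are taken over $S$.

Fix $e\geq2g'+6$. Let $V\to S$ be the affine bundle of pairs $(x,y)$ of regular functions on $D\smallsetminus q$ with leading terms $\zeta^{-(e-1)}$ and $\zeta^{-e}$. Such a pair defines a map
$$\phi=(1:x:y)\colon D\longrightarrow\PP^2$$
of degree $e$. It is an immersion at $q$, and $q$ is the only point mapping to the line at infinity. We have $\phi(q)=(0:0:1)$.

Put $\delta=\binom{e-1}{2}-g'$, and define $\phi_0\colon\PP^1\to\PP^2$ by $\phi_0(w)=(1:w^{e-1}:w^e)$. Fix a union $H$ of $N\geq3\delta+r+4$ general lines $\ell_1,\dots,\ell_N$. Thus $H$ is nodal, its nodes lie in $\Aff^2$, and $H$ meets the image of $\phi_0$ transversely, at smooth points of both, away from $\phi_0(0)$ and $\phi_0(\infty)$.

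Let $U\subset V$ be the open subset where $\phi$ is birational onto its image, the curve $\phi(D)\cup H$ is nodal, and $\phi(\Sigma)$ lies in its smooth locus.

\begin{lemma}\label{lem:plane-disc}
The complement of $U$ is a finite union of discriminants. In each of them, $W$ is either $D^a\times F$ with $a\leq3$, or $(\Sigma\times_SD^a)\times F$ with $a\leq1$. Here $F$ is a point, a line, the plane or its flag variety. The class $c_{\rm top}(Q)$ is a polynomial in pullbacks of $c_1(\omega_{D/S})$, of $[q]$, of the diagonal and of classes on $F$.
\end{lemma}

\begin{proof}
Let $u,v,w$ be varying points of $D$, let $s$ vary in $\Sigma$, and let $b$ and $\ell$ denote a point and a line of $\PP^2$. The pair $(x,y)$ lies outside $U$ exactly when one of the following scheme-theoretic conditions can be satisfied.
$$
\begin{array}{l|l|c|c}
\text{condition}&F&\dim(W/S)&\operatorname{rk}Q\\ \hline
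2u\subset\phi^{-1}(b)&\PP^2&3&4\\
u+v+w\subset\phi^{-1}(b)&\PP^2&5&6\\
u+v\subset\phi^{-1}(b),\ \ 2u+2v\subset\phi^{-1}(\ell)&\{b\in\ell\}&5&6\\
u+v\subset\phi^{-1}(b)&\ell_j&3&4\\
2u\subset\phi^{-1}(\ell_j)&\text{a point}&1&2\\
u\subset\phi^{-1}(b)&\text{a node of }H&1&2\\
s+u\subset\phi^{-1}(b)&\PP^2&3&4\\
s\subset\phi^{-1}(\ell_j)&\text{a point}&0&1
\end{array}
$$
Each condition asks that some linear combinations of $1,x,y$ vanish, as sections of $\cO(eq)$, on the indicated divisors. This defines $Q$. In the third row, $Q$ is the bundle of restrictions of the two linear forms defining $b$ to $u+v$, together with a compatible restriction of the form defining $\ell$ to $2u+2v$. Adding the points of the divisors one at a time filters $Q$ by line bundles whose classes are of the stated kind.

Let $W^\circ$ be the locus where $u,v,w\neq q$ and $b\in\Aff^2$. There are no solutions outside $W^\circ$, by the behavior of $\phi$ at $q$ and because $\phi(q)\notin H$. Over $W^\circ$ the map to $Q$ is surjective, because $H^0(\cO((e-2)q))$ surjects onto the functions on any divisor of degree at most $4$ in $D\smallsetminus q$.
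\end{proof}

Choose a connected finite \'etale cover $U'\to U$ over which $\Sigma$ and the $\delta$ nodes of $\phi(D)$ split into sections. Then $(D,q,\Sigma)$ defines a morphism $U'\to\Mbar_{g',r+1}$.

\begin{proposition}\label{prop:plane}
There is a stable one-pointed curve $T$ such that the family $(D,q,\Sigma)\vee T$ over $U'$ is equivalent to a constant family.
\end{proposition}

\begin{proof}
Let $D\cup_\phi H$ be the stable curve obtained by gluing $D$ to $H$ along $\phi^{-1}(H)$, marked by $q$ and $\Sigma$. We compute its class in two ways.

First, let $B$ parametrize $\delta+r$ distinct points of $\Aff^2$ together with a form of degree $e+N$ which is singular at the first $\delta$ points and vanishes at the other points and at $(0:0:1)$. These conditions have total length $3\delta+r+1$, so they are independent. Hence $B$ is a vector bundle over an open subset of an affine space. Let $\Omega\subset B$ be the open subset where the plane curve is nodal and its normalization at the $\delta$ assigned nodes is a stable $(r+1)$-pointed curve. The family $D\cup_\phi H$ is pulled back from $\Omega$: we use the equation of $\phi(D)$, normalized by the coefficient of $x^e$, times the equation of $H$. By Lemma~\ref{lem:equiv}(2), the family is equivalent to a constant one.

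Second, let $\mathcal{D}\to U'\times\Aff^1$ be the blowup of $D\times\Aff^1$ along $q\times\{0\}$, and let $t$ be the coordinate of $\Aff^1$. The fiber over $t=0$ is the union of $D$ and a line with coordinate $w=t/\zeta$, attached at $w=0$. The strict transform of $q$ meets this line at $w=\infty$. The formula
$$\phi_t=(1:t^{e-1}x:t^ey)$$
defines a morphism on $\mathcal{D}$. For $t=1$ it is $\phi$. For $t=0$ it contracts $D$ to $(1:0:0)$ and restricts to the map $\phi_0$ on the line.

Over an open set containing $t=0$ and $t=1$, the preimage of $H$ is \'etale, avoids the nodes and the markings, and embeds in the smooth locus of $H$. Gluing $H$ along this preimage gives a family of stable curves. By Lemma~\ref{lem:equiv}(1), the family $D\cup_\phi H$ is equivalent to the fiber over $t=0$. That fiber is $D$ glued at $q$ to a constant two-pointed curve with only rational components. By Lemma~\ref{lem:equiv}(3), it is equivalent to $(D,q,\Sigma)\vee T$, where $T$ is a curve of the appropriate genus with only rational components.
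\end{proof}

\section{Spectral curves and level structures}\label{sec:3}

Let $S$ be a connected component of $\cF_{g,n}$, and let $P\to C$ be the universal cover. Let $D\subset P$ be the connected component containing $\tilde p_1$. It has connected fibers over $S$, and $\rho\colon D\to C$ is a torsor under a subgroup $G'\subset G$, of order $m$ say. For every $l$ choose a $G$-translate $q_l$ of $\tilde p_l$ which lies in $D$, with $q_1=\tilde p_1$. The pullback of the torsor $P$ to $D$ is canonically trivial.

Suppose for now that $m\geq2$. Fix $d\gg0$ and set $L=\cO_C(dp_1)$. Choose general constants $b_i,c_i$ for $1\leq i\leq m$, so that the numbers
$$e_{ij}=-\frac{c_i-c_j}{b_i-b_j}\qquad(i<j)$$
are defined, nonzero and distinct. Let $V_1\to S$ be the affine bundle of pairs $(x,f)$, where $x\in H^0(C,L)$ has leading term $\zeta^{-d}$ and $f\in H^0(D,\rho^*L)$. For $1\neq\gamma\in G'$ put $f_\gamma=f-\gamma^*f$. Let $U_1\subset V_1$ be the open subset where:
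\begin{enumerate}
\item every $x-e_{ij}$ has simple zeros, away from the $p_l$;
\item every $f_\gamma$ has simple zeros, away from the $q_l$;
\item for $\gamma\neq\gamma'$, the sections $f_\gamma$ and $f_{\gamma'}$ have no common zero.
\end{enumerate}

\begin{remark}\label{rem:spectral-disc}
The complement of $U_1$ is a finite union of discriminants. For multiple zeros we take $W=D$ and $Q$ the bundle of first-order jets of $\rho^*L$. For common zeros we take $W=D$ and $Q=\rho^*L^{\oplus2}$. For zeros at a marking we take $W=S$ and $Q$ trivial of rank one.

The zero locus $Z_\gamma\subset D\times_SU_1$ of $f_\gamma$ is finite and \'etale over $U_1$. Its class is $c_1(\rho^*L)$, and it is open in an affine bundle over $D$.
\end{remark}

Over $U_1$, the section $f$ immerses $D$ in the total space of $L$. The image $\overline{D}$ is a nodal curve with equation $\prod_{\gamma\in G'}(z-\gamma^*f)=0$. It is obtained from $D$ by identifying $u$ with $\gamma u$ for every $u\in Z_\gamma$. We mark $\overline{D}$ by the images of the $q_l$, and equip it with the pullback of $P$ and of the lifts $\tilde p_l$.

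Denote by $\eta\in A_n(U_1)$ the class of the universal cover, and by $\xi\in A_1(U_1)$ the class obtained by forgetting $p_2,\dots,p_n$.

\begin{lemma}\label{lem:spectral}
There is a tail $T$ such that $[\overline{D}]=[T]\,\xi^{m-1}\eta$ in $A_n(U_1)$.
\end{lemma}

\begin{proof}
Let $B\to U_1$ parametrize polynomials
$$z^m+a_1z^{m-1}+\dots+a_m,\qquad a_i\in H^0(C,L^{\otimes i}),$$
together with a root $z_l\in L|_{p_l}$ over each marking. Given the $z_l$ and $a_1,\dots,a_{m-1}$, the section $a_m$ is subject to $n$ independent affine conditions. So $B$ is a composite of affine bundles. Let $\Omega\subset B$ be the open subset where the marked spectral curve is stable. Pulling back $P$ to the spectral curve defines a morphism from $\Omega$ to a stack of $G$-covers.

One section of $\Omega$ is given by $\overline{D}$. Another is given by $\prod_i(z-c_i-b_ix)$, marked on the first factor. This curve consists of $m$ copies of $C$, with the $i$-th and the $j$-th glued along $x=e_{ij}$. By Lemma~\ref{lem:equiv}(1), the two families are equivalent.

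Now let $\mathcal{C}$ be the blowup of $C\times\Aff^1$ along $p_1\times\{0\}$. The function $t^dx$ is a morphism from $\mathcal{C}$ to $\PP^1$. For $t=0$ it vanishes on $C$ and equals $w^d$ on the exceptional line. Glue $m$ copies of $\mathcal{C}$ along the divisors $t^dx=e_{ij}$, keep the markings on the first copy, and pull back $P$. This is a family of stable covers over an open set containing $t=0$ and $t=1$.

For $t=1$ we recover the second section. For $t=0$ we get $m$ copies of $C$, each attached at $p_1$ to one constant curve with only rational components. On this curve the torsor is trivialized by $\tilde p_1$. We conclude by parts (1) and (3) of Lemma~\ref{lem:equiv}.
\end{proof}

We now apply Section~\ref{sec:2} to the curve $D$ over $U_1$, with $q=q_1$ and with $\Sigma$ the disjoint union of $q_2,\dots,q_n$ and of the $Z_\gamma$. If $m=1$ we take $U_1=S$ and $\overline{D}=D$, and there are no $Z_\gamma$. We obtain a nonempty open subset $U$ of an affine bundle over $U_1$.

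\begin{proposition}\label{prop:generic}
There is a tail $T$ such that the family $C\vee T$ over $U$ is equivalent to a constant family.
\end{proposition}

\begin{proof}
Over $U'$, the cover $\overline{D}$ is obtained from the pointed curve $(D,q,\Sigma)$ by a fixed procedure. We take the trivial torsor, glue it over fixed pairs of markings by fixed elements of $G$, and choose fixed lifts of the other markings. This procedure is a morphism of moduli stacks, and it commutes with attaching a tail with trivial torsor. By Proposition~\ref{prop:plane}, the family $\overline{D}\vee T'$ is equivalent to a constant one over $U'$ for some tail $T'$. The same then holds over $U$. If $m=1$ we are done.

Let $m\geq2$, and let $\xi_0$ and $\eta_0$ be the classes of the constant families given by a point of $U$. By Lemma~\ref{lem:spectral}, there is a tail, with class $c$, such that $c\,\xi^{m-1}\eta$ is constant. Restricting to our point gives
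\begin{equation}\label{eq:power}
c\,\xi^{m-1}\eta=c\,\xi_0^{m-1}\eta_0 .
\end{equation}
Forgetting the markings, we get $c\,(\xi^m-\xi_0^m)=0$.

Put $\epsilon=\xi-\xi_0$, so that $\epsilon^N=0$ for some $N$. We can write $\xi^m-\xi_0^m=\epsilon\,(m\xi_0^{m-1}+\epsilon v)$, where $v$ is a polynomial in $\epsilon$ and $\xi_0$. Therefore $m\xi_0^{m-1}$ and $-\epsilon v$ act in the same way on $c\epsilon$, and
$$c\,\epsilon\,(m\xi_0^{m-1})^N=c\,\epsilon\,(-\epsilon v)^N=0 .$$
Setting $c_1=c\,\xi_0^{N(m-1)}$, we have shown that $c_1\xi=c_1\xi_0$. Together with \eqref{eq:power}, this gives
$$c_1\xi_0^{m-1}\eta=c_1\xi^{m-1}\eta=c_1\xi_0^{m-1}\eta_0 .$$
Since $c_1\xi_0^{m-1}$ is the class of a tail, the statement follows.
\end{proof}

\section{Description of the classes supported on the discriminant}\label{sec:4}

Fix $k\geq1$. Let $\pi\colon P^b\times Y\to\cF_{g,n}\times Y$ be the projection from the $b$-th fiber power of the universal curve $P$. Let $\omega_i$ be the relative canonical class of the $i$-th factor.

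\begin{definition}
For $a\geq0$, we denote by $K^a_{g,n}(Y)\subset\CH^*(\cF_{g,n}\times Y)$ the $R_{g,n}(Y)$-submodule generated by the classes
$$\pi_*(\omega_1^{e_1}\cdots\omega_b^{e_b}\,\beta),\qquad 0\leq b\leq a,\quad e_i\geq0,\quad\beta\in\CH^{<k}(P^b\times Y).$$
\end{definition}

\begin{remark}\label{rem:diag}
Call \emph{diagonals} the divisors $\{u_i=\gamma u_j\}$ and $\{u_i=\gamma\tilde p_l\}$ of $P^b$, for $\gamma\in G$ and $i\neq j$. Each is a copy of $P^{b-1}$. The restriction to a diagonal of a class $\omega_i$, or of the class of a diagonal, is up to sign zero, a class $\omega_j$ or $\psi_l$, or the class of a diagonal. By the projection formula and induction on $b$, inserting a nonempty product of diagonals in a generator of $K^a_{g,n}(Y)$ produces an element of $K^{a-1}_{g,n}(Y)$.
\end{remark}

\begin{proposition}\label{prop:kernel}
For all $g$ and $n$ there is a tail $T$, of genus $h$ say, such that for every $Y$
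$$\sigma_T\CH^k(\cF_{g+h,n}\times Y)\subset R_{g,n}(Y)+K^3_{g,n}(Y).$$
\end{proposition}

\begin{proof}
Let $T$ be the product of the tails given by Proposition~\ref{prop:generic} for the finitely many components $S$ of $\cF_{g,n}$. Over each $U\times Y$, a class in the image of $\sigma_T$ is pulled back from $Y$. It is therefore enough to show that the kernel of $\CH^k(S\times Y)\to\CH^k(U\times Y)$ lies in $K^3_{g,n}(Y)$.

By Lemmas~\ref{lem:excision} and~\ref{lem:plane-disc}, the kernel of $\CH^k(U_1\times Y)\to\CH^k(U\times Y)$ is spanned by pushforwards of classes $c_{\rm top}(Q)\beta$, with $\beta\in\CH^{k-1}(W\times Y)$. There are two cases.

Suppose that $W=(D^a\times_SU_1)\times F$; this includes the components of $\Sigma$ given by the $q_l$. The scheme $U_1$ is open in an affine bundle over $S$, and $F$ is cellular. So $\beta$ is a sum of products of a class on $F$ and a class of codimension less than $k$ on $D^a\times Y$. Pushing forward along $F$ and using Remark~\ref{rem:diag}, we find the pullback of an element of $K^3_{g,n}(Y)$.

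Suppose that $W=(Z_\gamma\times_SD^a)\times F$ with $a\leq1$. By Remark~\ref{rem:spectral-disc}, the class $\beta$ is pulled back from $D^{a+1}\times F\times Y$, and the class of $Z_\gamma$ is a sum of diagonals. We conclude as before.

After subtracting an element of $K^3_{g,n}(Y)$, we are left with a class which vanishes on $U_1\times Y$. It lies in $K^1_{g,n}(Y)$, by Lemma~\ref{lem:excision} and Remark~\ref{rem:spectral-disc}.
\end{proof}

\section{The induction and the stable Chow ring}\label{sec:5}

Consider the following statement.
\begin{itemize}
\item[$(*)_k$] For all $g\geq2$ and $n\geq1$ there is a tail $T$, of genus $h$ say, such that $\sigma_T\CH^{\leq k}(\cF_{g+h,n}\times Y)\subset R_{g,n}(Y)$ for every $Y$.
\end{itemize}
By \eqref{eq:comp}, if $T$ has this property, then so does $T\vee T'$ for every tail $T'$.

\begin{lemma}\label{lem:induction}
Assume $(*)_{k-1}$. For all $a$, $g$ and $n$ there is a tail $T$, of genus $h$ say, such that $\sigma_TK^a_{g+h,n}(Y)\subset R_{g,n}(Y)$ for every $Y$.
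\end{lemma}

\begin{proof}
We argue by induction on $a$. The case $a=0$ is $(*)_{k-1}$. For $a\geq1$, let $T_1$ be a tail which works for $a-1$, $g$ and $n$, and let $g_1$ be the sum of $g$ and the genus of $T_1$. Let $T_2$ be given by $(*)_{k-1}$ for the pair $(g_1,n+a)$, and let $g_2$ be the sum of $g_1$ and the genus of $T_2$. We show that $T_1\vee T_2$ works. Forgetting points, $T_2$ also works for $(g_1,n+b)$ with $b\leq a$ after we multiply it by the tails for these pairs, which we assume done from the start.

Consider a generator $\alpha=\pi_*(\tau\beta)$ of $K^a_{g_2,n}(Y)$, where $\tau$ is a monomial in $\omega_1,\dots,\omega_b$. Let $\overline{P}$ be the universal cover over the torsor locus of $\Mbar^G_{g_2,n}$. Extend $\beta$ to a cycle class $\bar\beta$ on $\overline{P}^b\times Y$, and extend $\tau$ using the relative dualizing sheaf. Refined Gysin homomorphisms commute with Chern classes and with proper pushforward, so
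$$\sigma_{T_2}(\alpha)=\pi_*\bigl(\tau\cap s_{T_2}^!\bar\beta\bigr).$$

The pullback of $\overline{P}$ to $\cF_{g_1,n}$ is the union of $P$ and a constant nodal curve. Let $X$ be the normalization of the constant curve. The $b$-th fiber power of this union contains $\cF_{g_1,n+b}$ as an open subscheme, namely the complement of the diagonals in $P^b$. The restriction of $s^!_{T_2}\bar\beta$ to $\cF_{g_1,n+b}\times Y$ is $\sigma_{T_2}(\beta|_{\cF_{g_2,n+b}\times Y})$, which is tautological by the choice of $T_2$.

This restriction thus extends to a class $\theta$ on $P^b\times Y$ which, on each connected component, is a polynomial in the $\omega_i$ with coefficients in $R_{g_1,n}(Y)$. By the localization sequence, $s^!_{T_2}\bar\beta-\theta$ is a sum of pushforwards of classes of codimension less than $k$ on
\begin{itemize}
\item the diagonals of $P^b\times Y$, and
\item the schemes $P^{j}\times X^{b-j}\times Y$ with $j<b$.
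\end{itemize}

On $P$, the dualizing sheaf of the union is $\omega_P$ twisted by the points over $p_1$. On $X$ it is a constant line bundle. Each component of $P$ is \'etale over $C$, so the pushforward of $\omega_i^{e+1}$ from it is a multiple of $\kappa_e$. It follows, as in Remark~\ref{rem:diag}, that $\theta$ contributes a tautological class to $\sigma_{T_2}(\alpha)$. Every other term contributes the pushforward, along $Y'=X^{b-j}\times Y\to Y$, of an element of $K^{a-1}_{g_1,n}(Y')$; for the diagonals we have $Y'=Y$.

The homomorphism $\sigma_{T_1}$ sends $K^{a-1}_{g_1,n}(Y')$ to $R_{g,n}(Y')$ and commutes with pushforward to $Y$. Hence $\sigma_{T_1}\sigma_{T_2}(\alpha)$ is tautological.
\end{proof}

We can now prove the statement in finite genus.

\begin{theorem}\label{theo:main}
Let $G$ be a finite group, and let $g\geq2$, $n\geq1$ and $k\geq0$. There is a tail $T$, of genus $h$ say, such that for every smooth quasi-projective $Y$ the image of
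$$\sigma_T\colon\CH^{\leq k}(\cF_{g+h,n}\times Y)\longrightarrow\CH^{\leq k}(\cF_{g,n}\times Y)$$
consists of tautological classes.
\end{theorem}

\begin{proof}
The statement $(*)_0$ is clear. Assume $(*)_{k-1}$. Let $T_1$, of genus $h_1$, be given by Lemma~\ref{lem:induction} for $a=3$. Let $T_2$ be given by Proposition~\ref{prop:kernel} in genus $g+h_1$. The module $K^3_{g+h_1,n}(Y)$ contains all classes of codimension less than $k$. So $\sigma_{T_2}$ maps $\CH^{\leq k}$ into $R_{g+h_1,n}(Y)+K^3_{g+h_1,n}(Y)$, and $\sigma_{T_1}$ maps the latter into $R_{g,n}(Y)$. We take $T=T_1\vee T_2$.
\end{proof}

\subsection*{Passing to the limit}

Choose one tail in each connected component of $\Mbar^G_{h,1}$, for $1\leq h\leq|G|$. Let $E$ be the product of these tails, and let $e$ be its genus. Put $g_j=2+je$ and
$$\Pi=\varinjlim_j\pi_0(\cF_{g_j,1}),\qquad\CH^k_{\rm st}(G)=\varprojlim_j\CH^k(\cF_{g_j,1}),$$
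where the transition maps are given by $s_E$ and $\sigma_E$. We write $\Lambda=\QQ[\kappa_1,\kappa_2,\dots]$, with $\kappa_i$ in degree $i$.

\begin{theorem}\label{theo:stable}
For every finite group $G$, the $\kappa$-classes induce isomorphisms
$$\operatorname{Map}(\Pi,\Lambda^k)\simeq\CH^k_{\rm st}(G)\qquad(k\geq0),$$
compatible with products. In other words, the stable Chow ring of each component in $\Pi$ is $\QQ[\kappa_1,\kappa_2,\dots]$.
\end{theorem}

\begin{proof}
The ring $A=A_1(\operatorname{Spec}\mathbb{C})$ is spanned by tails, and $\sigma_t$ is defined by linearity for homogeneous $t\in A$. Fix $g$ and $k$. By \eqref{eq:comp}, the homogeneous elements $t$ such that $\sigma_t$ maps $\CH^k$ to tautological classes on $\cF_{g,1}$ span a homogeneous ideal $I_{g,k}\subset A$. By Theorem~\ref{theo:main}, this ideal contains a tail $T$.

We claim that $T$ lies in the same component as a product of the chosen tails. Take a torsor on a smooth curve of genus $h>|G|$, with monodromies $a_i,b_i$ along standard generators. Two of the products $\prod_{i\leq j}[a_i,b_i]$, for $0\leq j<h$, must coincide. So there is a separating simple closed curve with trivial monodromy which has positive genus on both sides. Pinching it, together with a parallel curve on the other side of the marked point, degenerates the torsor to a product of two tails of smaller genus. The claim follows by induction on $h$.

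This product differs from $T$ by a nilpotent element of $A$, and it divides a power of $E$. Hence $I_{g,k}$ contains a power of $E$. Therefore every term of a compatible sequence in $\CH^k_{\rm st}(G)$ lies in the image of
$$\operatorname{Map}(\pi_0(\cF_{g_j,1}),\Lambda^k)\longrightarrow\CH^k(\cF_{g_j,1}).$$

For $j\gg0$ this map is injective. Indeed, each component of $\cF_{g_j,1}$ is a finite \'etale cover of the moduli space of curves with a nonzero tangent vector. By \cite{Har1}, \cite{Mil} and \cite{Mor}, the monomials of degree $k$ in the $\kappa_i$ are linearly independent in the cohomology of that space when the genus is large. We conclude by passing to the limit.
\end{proof}

\subsection*{Prym curves and spin curves}

Let $G=\ZZ/2$. Then $\cF_{g,1}$ parametrizes curves with a nonzero tangent vector and a class $\chi\in H^1(C,\ZZ/2)$. Let $\cR^1_g$ be the component where $\chi\neq0$. Let $\cS^1_g$ be the moduli space of curves with a nonzero tangent vector and a theta characteristic, that is, a quadratic refinement of the intersection form on $H^1(C,\ZZ/2)$ \cite{Mum2}. It has two components $\cS_g^{1,\pm}$, distinguished by the parity.

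These covers extend to finite \'etale covers over the curves of compact type, where $H^1(C,\ZZ/2)$ is still a local system. So the proof of Lemma~\ref{lem:sigma} defines stabilization maps for $\cS^1_g$ as well. Fix an elliptic curve $E_0$. We stabilize $\cR^1_g$ by $E_0$ with any fixed class in $H^1(E_0,\ZZ/2)$, and $\cS_g^{1,\pm}$ by $E_0$ with a fixed even quadratic form $q_0$.

\begin{corollary}\label{cor:spin}
Taking limits degree by degree, we have
$$\varprojlim_g\CH^*(\cR_g^1)\simeq\varprojlim_g\CH^*(\cS_g^{1,+})\simeq\varprojlim_g\CH^*(\cS_g^{1,-})\simeq\QQ[\kappa_1,\kappa_2,\dots].$$
\end{corollary}

\begin{proof}
Let $J\subset A$ be the intersection of the radicals of all the ideals $I_{g,k}$. Put $a=[E_0,0]$ and $b=[E_0,\chi_0]$ for some $\chi_0\neq0$. In each genus there are two components, so $E$ is a power of $b$ up to nilpotents. By the proof of Theorem~\ref{theo:stable}, we have $b\in J$.

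Consider the locally constant functions $(-1)^{\langle\chi,\chi'\rangle}$ and $(-1)^{q(\chi)}$ on the fiber products of our finite \'etale covers. As kernels of correspondences, they define maps
$$\Phi\colon\CH^*(\cF_{g,1})\to\CH^*(\cF_{g,1}),\qquad\Psi\colon\CH^*(\cF_{g,1})\to\CH^*(\cS^1_g).$$
By the orthogonality of characters, $\Phi$ and $\Psi$ are isomorphisms, with inverses $4^{-g}$ times their transposes. These maps and their inverses preserve the polynomials in the $\kappa_i$ with locally constant coefficients. Both kernels are multiplicative under $\vee$, so base change gives
$$\sigma_b\circ\Phi=\Phi\circ\sigma_t,\qquad\sigma_{(E_0,q_0)}\circ\Psi=\Psi\circ\sigma_{t'},$$
where
$$t=\sum_\chi(-1)^{\langle\chi_0,\chi\rangle}[E_0,\chi],\qquad t'=\sum_\chi(-1)^{q_0(\chi)}[E_0,\chi].$$

The first identity shows that $t\in J$. Up to nilpotents we have $t=a-b$, so $a\in J$. Therefore every $[E_0,\chi]$ lies in $J$, and so does $t'$. This shows that compatible sequences are tautological for Prym curves and, by the second identity, for spin curves. The independence of the $\kappa_i$ follows as in Theorem~\ref{theo:stable}.
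\end{proof}

\begin{remark}
Our results concern the images of the stabilization maps and their inverse limit. We do not prove that the groups $\CH^k(\cF_{g,1})$ themselves are independent of $g$ for large $g$.
\end{remark}

\end{document}
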